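# Subgraph isomorphism beyond bounded treewidth: a counterexample to Grohe's embedding conjecture

Claude

*Autonomous unpublished manuscript*

## Abstract

Grohe conjectured that subgraph isomorphism, parameterized by the pattern, is fixed-parameter tractable for a class of patterns only if the class has bounded treewidth. We disprove this. For every ε > 0 we construct a decidable, hereditary class of bipartite graphs of unbounded treewidth whose members H can be detected in an arbitrary n-vertex graph in deterministic time $f(|V(H)|)\,n^{\omega+\varepsilon}$, where ω is the matrix multiplication exponent. The same construction gives patterns of arbitrarily large treewidth that are detected by constant-depth circuits of size $O(n^{3+\varepsilon})$. In the other direction, we prove the conjectured hardness for all recursively enumerable classes that are closed under subgraphs.

## 1. Introduction

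Graphs are finite and simple, and $v(G)$ and $e(G)$ denote the numbers of vertices and edges. An *embedding* is an injective homomorphism. We say that $G$ *contains* $H$ if $H$ embeds in $G$, and otherwise that $G$ is *$H$-free*. For a class $\mathcal H$ of graphs, $p\text{-Emb}(\mathcal H)$ is the following problem: given a pattern $H\in\mathcal H$ and an arbitrary host graph $G$ on $n$ vertices, decide whether $G$ contains $H$. The parameter is $v(H)$. In database terms, we evaluate a Boolean conjunctive query whose variables must take distinct values.

### Previous results

Plehn and Voigt [13] proved that $p\text{-Emb}(\mathcal H)$ is fixed-parameter tractable when $\mathcal H$ has bounded treewidth. Alon, Yuster and Zwick [1] obtained this by color coding. Chen and Müller [4] refined it, placing the problem in para-L, PATH and TREE for bounded tree depth, pathwidth and treewidth, respectively. They describe the classification of all embedding problems as "famously open". The expected answer has been the following.

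**Embedding conjecture** (Grohe [9]; see [6, 12]). *Let $\mathcal H$ be recursively enumerable. Then $p\text{-Emb}(\mathcal H)$ is fixed-parameter tractable if and only if $\mathcal H$ has bounded treewidth, and it is W[1]-hard otherwise.*

The main cases in which hardness is known are:

- classes whose homomorphic cores have unbounded treewidth, by Grohe's theorem on homomorphisms [9]. This covers sufficiently dense random patterns, for which Wang [16] recently determined the threshold for being a core;
- complete bipartite graphs, by Lin [12];
- grids, walls and other classes with suitable "rigid skeletons", by Chen, Grohe and Lin [6].

The neighboring problems all support the conjecture. The colored version [9], the induced version [7] and the counting version [8] are hard for every recursively enumerable class of unbounded treewidth.

There is a parallel question for circuits. Li, Razborov and Rossman [11] proved that the colored problem for a pattern of treewidth $t$ needs constant-depth circuits of size $n^{\Omega(t/\log t)}$. They left open whether large treewidth forces a large exponent for the uncolored problem.

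### New results

**Theorem 1.** *For every $\varepsilon>0$ there is a decidable class $\mathcal H$ of bipartite, 2-degenerate graphs such that:*

1. *$\mathcal H$ is closed under induced subgraphs and has unbounded treewidth;*
2. *$p\text{-Emb}(\mathcal H)$ can be solved deterministically in time $f(v(H))\cdot n^{\omega+\varepsilon}$ for a computable function $f$.*

So the "only if" part of the conjecture is false unconditionally, and the hardness part is false unless FPT = W[1]. Graphs are structures with one binary relation, so the same holds for the version of the conjecture for relational structures.

**Theorem 2.** *For every $\varepsilon>0$ and every $t$ there is a connected bipartite graph $H$ of treewidth at least $t$ such that containing $H$ is decided by unbounded fan-in Boolean circuits of constant depth and size $O(n^{3+\varepsilon})$.*

As in [11], the depth and the implied constant may depend on the pattern. Theorem 2 answers the circuit question negatively. Together with [11], it shows unconditionally that the colored exponent is not bounded by any function of the uncolored exponent.

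Our last result shows that "induced subgraphs" cannot be replaced by "subgraphs" in Theorem 1, unless FPT = W[1].

**Theorem 3.** *If $\mathcal H$ is recursively enumerable, closed under subgraphs and of unbounded treewidth, then $p\text{-Emb}(\mathcal H)$ is W[1]-hard under fpt many-one reductions.*

### Method and credits

For each $m$ and each $\gamma>0$ we construct a pattern with a $K_m$ minor and two further properties.

- Every host of average degree more than $Cn^\gamma$ contains the pattern (Section 3).
- However its edges are oriented, the pattern is covered by sets of at most $m$ vertices, each reachable from a single vertex. These sets interact along an outerplanar graph (Section 4).

By the first property, we either accept at once or orient the host with out-degree $O(n^\gamma)$. By the second, it then remains to solve constraint satisfaction problems of treewidth 2 with domains of size $O(n^{1+\gamma m})$. Decreasing $\gamma$ makes the pattern larger but does not change $m$, so $\gamma m$ can be made as small as we like.

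The patterns are a bipartite variant of the *layered wheels* of Sintiari and Trotignon [14], which were introduced in the study of induced subgraphs and treewidth. Playing an extremal bound against an algorithm for sparse hosts is familiar from even cycle detection [2, 17]. The ball-growing argument in Section 3 follows an idea of Kostochka and Pyber [10]. Enumerating partial maps from the sources of an oriented pattern is the idea behind Bressan's dag tree decompositions [3]. The decomposition in Section 4 is a *graph deconstruction* in the sense of Chen and Müller [5].

## 2. The patterns

Fix $m\ge2$ and an odd integer $\ell\ge3$. The graph $W_{m,\ell}$ has the vertices
$$(i,x),\qquad 1\le i\le m,\quad 0\le x<(2\ell)^i .$$
The vertex $(i,x)$ lies in *layer* $i$. Its *parity* is that of $x$, and it is *marked* if $\ell$ divides $x$.

For $i\ge 2$, the *parent* of $(i,x)$ is $(i-1,\lfloor x/(2\ell)\rfloor)$. The parent relation is auxiliary and does not by itself define edges. Every vertex $(i,x)$ with $i<m$ has exactly two marked children, $(i+1,2\ell x)$ and $(i+1,2\ell x+\ell)$. One is even and the other is odd.

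Some vertices $v$ have an *anchor* $a(v)$. Unmarked vertices and vertices of layer 1 have none. For a marked vertex $v$ with parent $u$, put
$$
a(v)=\begin{cases}u&\text{if $u$ and $v$ have different parities,}\\ a(u)&\text{if $u$ and $v$ have the same parity.}\end{cases}
$$
In the second case, $v$ has no anchor if $u$ has none.

The edges of $W_{m,\ell}$ are:

- the *layer edges* $(i,x)(i,x+1)$, which make each layer a path;
- the *anchor edges* $v\,a(v)$.

Two facts follow directly from the definition.

**(A)** The anchor of $v$, if it exists, lies in an earlier layer than $v$ and has the opposite parity.

**(B)** Suppose $u$ is not in the last layer, and $s=u$ or $s=a(u)$. Then the marked child of $u$ whose parity is opposite to that of $s$ has anchor $s$.

For $L\ge2$, call a graph *$L$-constructible* if it can be built from the empty graph by steps of two kinds:

- a *vertex step* adds a new vertex with at most one neighbor;
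- an *ear step* joins two distinct existing vertices by a path of length at least $L$ whose interior vertices are new.

Such a graph is 2-degenerate. Its girth exceeds $L$, because every cycle is created by an ear step and contains that entire ear.

**Lemma 4.** *The graph $W_{m,\ell}$ is connected, bipartite and $\ell$-constructible. It has at most $2(2\ell)^m$ vertices and treewidth at least $m-1$.*

*Proof.* By (A), parity is a proper 2-coloring. By repeated use of (B), every vertex is the anchor of some vertex in each later layer. Contracting each layer therefore gives $K_m$. This proves connectivity and the treewidth bound. The vertex count is a geometric sum.

Build the layers in order. Within a layer, first add the marked vertices by vertex steps. Then join consecutive marked vertices by ears of length $\ell$. Finally add the last $\ell-1$ vertices of the layer by vertex steps. ∎

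## 3. Every slightly dense graph contains the pattern

Fix $\delta>0$ and an integer $r\ge1$, and put
$$\eta=(1+\delta)^{-r},\qquad \Phi(G)=\frac{e(G)}{v(G)^{1+\delta}}.$$
Call a graph with at least one edge *balanced* if none of its nonempty subgraphs has larger $\Phi$. Every graph $G$ with an edge has a balanced subgraph $G'$ with $\Phi(G')\ge\Phi(G)$.

Let $G$ be balanced, with $N$ vertices and $\Phi(G)=K$. For every $S\subseteq V(G)$, the number of edges with an end in $S$ is at least
$$K\bigl(N^{1+\delta}-(N-|S|)^{1+\delta}\bigr)\ \ge\ KN^\delta|S|. \tag{1}$$
In particular, $G$ has minimum degree at least $K$. It is also connected, since $x^{1+\delta}+y^{1+\delta}<(x+y)^{1+\delta}$ for $x,y>0$.

The next lemma allows us to add one ear, of exactly prescribed length, at a small cost in $\Phi$. Bipartite graphs come with fixed sides, which their subgraphs inherit.

**Lemma 5.** *Let $h,n\ge1$ be integers and let $\Lambda=2(r+1)^2n^\eta$. Let $G$ be bipartite, with at most $n$ vertices and $\Phi(G)\ge h\Lambda$. Then $G$ has a subgraph $G'$ with $\Phi(G')\ge\Phi(G)/\Lambda$ and the following property.*

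*Let $S\subseteq V(G')$ and let $u,v\in S$ be distinct. Let $L\ge 2r+2$ satisfy $|S|+L-1\le h$, with $L$ even exactly when $u$ and $v$ are on the same side. Then $G$ has a $u$–$v$ path of length exactly $L$ with no interior vertex in $S$.*

*Proof.* By passing to a subgraph we may assume that $G$ is balanced. Put $N=v(G)$ and $K=\Phi(G)$.

*Step 1: two dense levels near a root.* Fix a breadth-first search tree of $G$, and let $B_i$ be the set of vertices of depth at most $i$. By (1) and balance,
$$KN^\delta|B_i|\le e(G[B_{i+1}])\le K|B_{i+1}|^{1+\delta}.$$
Hence $|B_{i+1}|/N\ge(|B_i|/N)^{1/(1+\delta)}$. Since $|B_0|=1$, we get $|B_r|\ge N^{1-\eta}$. By (1), at least $KN^{1+\delta-\eta}$ edges have an end in $B_r$.

As $G$ is bipartite, every edge joins consecutive levels. So for some $i\le r$, the number of edges between the level $X$ of depth $i$ and the level $Y$ of depth $i+1$ is at least
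$$M:=\frac{KN^{1+\delta-\eta}}{r+1}\ \ge\ 2h(r+1)N .$$

*Step 2: a common branching vertex.* We regard each vertex as a descendant of itself in the search tree. For $y\in Y$, let $X_y$ be its set of neighbors in $X$. Call $y$ *heavy* if $|X_y|>h(r+1)$.

Call a vertex $t$ of depth $k\le i$ *good for $y$* if all but at most $hk$ vertices of $X_y$ descend from $t$. The root is good. For heavy $y$, choose a good vertex $t(y)$ of maximum depth. This depth is less than $i$, since otherwise $|X_y|\le hi+1\le h(r+1)$. No child of $t(y)$ is good for $y$, so
$$\text{for each child $t'$ of $t(y)$, more than $h$ vertices of $X_y$ descend from $t(y)$ but not from $t'$.}\tag{2}$$

Keep the edges $xy$ between $X$ and $Y$ for which $y$ is heavy and $x$ descends from $t(y)$. This discards at most $h(r+1)$ edges at each $y$, so at least $M/2$ edges remain. For at least $M/(2(r+1))$ of them, the depth of $t(y)$ is the same. These edges form a graph on at most $N$ vertices with
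$$\Phi\ \ge\ \frac{KN^{-\eta}}{2(r+1)^2}\ \ge\ \frac K\Lambda\ \ge\ h .$$
Let $G'$ be a balanced subgraph of this graph with $\Phi(G')\ge K/\Lambda$. Then $G'$ is connected and has minimum degree at least $h$.

If $y,y'\in Y$ have a common neighbor $x$ in $G'$, then $t(y)$ and $t(y')$ are ancestors of $x$ of the same depth, so they are equal. By connectivity, $t(y)$ is the same vertex $t$ for all $y\in Y\cap V(G')$. Write its depth as $i-j$, where $1\le j\le r$.

*Step 3: the path.* Let $S,u,v,L$ be as in the statement. If $v\in X$, put $x'=v$ and $p=0$. Otherwise let $x'$ be a neighbor of $v$ in $G'$ outside $S$, and put $p=1$.

Starting at $u$, greedily grow a path $P$ in $G'$ of length $L-2j-p-1\ge0$ whose other vertices avoid $S\cup\{x'\}$. These choices are possible because $G'$ has minimum degree at least $h$, while the final set $U=S\cup\{x'\}\cup V(P)$ has only $|S|+L-1-2j<h$ elements. By the parity assumption, the last vertex $y$ of $P$ is on the side opposite to $x'$. Thus $y\in Y$.

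Let $t'$ be the child of $t$ from which $x'$ descends. By (2), some $x\in X_y\setminus U$ descends from $t$ but not from $t'$. The tree path from $x$ to $x'$ has length exactly $2j$. Its interior vertices have depth less than $i$, so they are outside $U\subseteq X\cup Y$.

Follow $P$, then the edge $yx$, then this tree path, and finally the edge $x'v$ if $p=1$. This is the required path of length $L$. ∎

**Proposition 6.** *Let $H$ be a bipartite, $(2r+2)$-constructible graph with $h$ vertices. Every $H$-free graph on $n$ vertices has fewer than*
$$2h\bigl(2(r+1)^2\bigr)^h\,n^{1+\delta+h\eta}$$
*edges.*

*Proof.* Fix $n$ and let $\Lambda$ be as in Lemma 5. Fix a bipartition of $H$, and let $\emptyset=H_0\subset H_1\subset\dots\subset H_k=H$ be its construction. Note that $k\le h$. We show by induction on $s$ that $H_s$ has a side-preserving embedding into every bipartite graph $G$ with at most $n$ vertices and $\Phi(G)\ge h\Lambda^s$. The case $s=0$ is trivial.

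Suppose step $s$ is a vertex step. Pass to a balanced subgraph of $G$ whose $\Phi$ is at least $\Phi(G)$, and embed $H_{s-1}$ there by induction. This subgraph has minimum degree at least $h$, and hence at least $h$ vertices on each side. So an unused vertex is available for the new vertex.

Suppose step $s$ is an ear step. Take $G'$ from Lemma 5, and embed $H_{s-1}$ in $G'$ by induction. The lemma, with $S$ the image of $H_{s-1}$, supplies the ear.

Finally, every graph has a spanning bipartite subgraph with at least half of its edges. So every $n$-vertex graph with at least $2h\Lambda^hn^{1+\delta}$ edges contains $H$. ∎

**Corollary 7.** *Given $m\ge2$ and a rational $\gamma>0$, one can compute an odd $\ell>m$ and an integer $C$ such that, for all $n$, every $W_{m,\ell}$-free graph on $n$ vertices has average degree at most $Cn^\gamma$.*

*Proof.* Put $\delta=\gamma/2$ and $\ell=2r+3$. The number $h=v(W_{m,\ell})\le2(4r+6)^m$ grows polynomially in $r$, while $\eta=(1+\delta)^{-r}$ decreases exponentially. Choose $r\ge m$ with $h\eta\le\gamma/2$, and apply Lemma 4 and Proposition 6. ∎

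## 4. Every orientation of the pattern is easy

Call a vertex set $Z$ of an oriented graph *rooted* if it is empty or has a vertex from which all of $Z$ is reachable by directed paths inside $Z$.

**Lemma 8.** *Let $H$ be an induced subgraph of $W_{m,\ell}$, with its edges oriented arbitrarily. One can compute an outerplanar graph $Q$ and sets $Z_q\subseteq V(H)$, for $q\in V(Q)$, such that:*

1. *each $Z_q$ is rooted and has at most $m$ elements;*
2. *for each vertex $v$ of $H$, the set $\{q: v\in Z_q\}$ is nonempty and connected in $Q$;*
3. *for each edge $uv$ of $H$, there are equal or adjacent nodes $q,q'$ with $u\in Z_q$ and $v\in Z_{q'}$.*

*Proof.* First let $H=W_{m,\ell}$. If $v$ has an anchor, let $s(v)\in\{v,a(v)\}$ be the tail of the oriented edge between $v$ and $a(v)$. Otherwise put $s(v)=v$. For $v$ outside the last layer, let $v^+$ be the marked child of $v$ whose parity is opposite to that of $s(v)$. By (B),
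$$a(v^+)=s(v).\tag{3}$$
The map $v\mapsto v^+$ is injective, since $v$ is the parent of $v^+$. So the maximal sequences $v,v^+,v^{++},\dots$ partition the vertex set. Call them *columns*. Every column ends in the last layer.

*The graph $Q$.* Let $F$ be the auxiliary graph consisting of all layer edges and all parent–child pairs. Draw the layers on successive horizontal lines, each in its natural order, and use straight edges. The parent map preserves the order, so there are no crossings. The drawing remains planar if we add a vertex below the last layer and join it to that whole layer.

Let $Q$ be obtained from $F$ by contracting each column to one node. Every column meets the last layer, so $Q$ together with a vertex adjacent to all its nodes is planar. Hence $Q$ is outerplanar.

*The sets.* For a column $q=(v_0,\dots,v_k)$, put
$$Z_q=\{a(v_0),v_0,\dots,v_k\},$$
omitting $a(v_0)$ if it is undefined. These vertices lie in different layers, so $|Z_q|\le m$.

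We claim that $\{a(v_0),v_0,\dots,v_j\}$ is rooted at $s(v_j)$ for every $j$. For $j=0$ this is the definition of $s$. By (3), the next vertex $v_{j+1}$ is joined by its anchor edge to the current root $s(v_j)$. The tail $s(v_{j+1})$ of that edge reaches both of its ends, and hence the whole enlarged set. This proves property 1. It also shows that $Z_q$ contains the anchor of every vertex of $q$ that has one.

Consequently each anchor edge lies within one set $Z_q$. Each layer edge joins adjacent columns. This proves property 3.

For property 2, suppose that $v\in Z_q$ but $v$ is not in the column $q$. Then $v=a(v_0)$, where $v_0$ is the first vertex of $q$. Let $u$ be the parent of $v_0$, and let $q'$ be the column of $u$. By the definition of anchors, $v=u$ or $v=a(u)$, so $v\in Z_{q'}$. The column $q'$ is adjacent to $q$ and starts in an earlier layer. Repeating this step leads to the column of $v$, through nodes whose sets all contain $v$.

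*Induced subgraphs.* For general $H$, extend its orientation to $W_{m,\ell}$ so that every edge with exactly one end in $V(H)$ points away from $V(H)$. Apply the construction above and replace each $Z_q$ by $Z_q\cap V(H)$. A directed path that ends in $V(H)$ lies entirely in $H$, so the new sets are rooted. Properties 2 and 3 are inherited. ∎

## 5. The algorithm

Let $H$ and $G$ be oriented graphs, and let $\chi:V(G)\to V(H)$ be a coloring. Call a map $g:Z\to V(G)$ with $Z\subseteq V(H)$ *admissible* if it sends arcs inside $Z$ to arcs of $G$ and satisfies $\chi(g(v))=v$ for all $v\in Z$. Admissible maps are injective.

**Lemma 9.** *Suppose that $Q$ and $(Z_q)$ satisfy the conclusion of Lemma 8 for $H$. Suppose that $G$ has $n$ vertices and out-degree at most $d$, where $d\ge1$, and put $N=nd^{m-1}$. Then one can decide whether there is an admissible map on $V(H)$ using at most $v(Q)$ products of Boolean matrices of dimensions at most $N$, and $O(N^2)$ further operations. The implied constant depends only on $H$ and $Q$.*

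*Proof.* Let $D_q$ be the set of admissible maps on $Z_q$. To list $D_q$, choose the image of the root in $n$ ways, and then follow a spanning out-tree of $Z_q$, with at most $d$ choices for each further vertex. Thus $|D_q|\le N$.

For each edge $qq'$ of $Q$, call $g\in D_q$ and $g'\in D_{q'}$ *compatible* if $g\cup g'$ is a well-defined admissible map on $Z_q\cup Z_{q'}$. Record compatibility in a Boolean matrix.

An admissible map on $V(H)$ restricts to a choice of maps $g_q\in D_q$ that is compatible along every edge of $Q$. Conversely, given such a choice, $\bigcup_q g_q$ is a well-defined map on $V(H)$ by property 2, and it is admissible by property 3.

To decide whether a compatible choice exists, repeatedly eliminate a node $q$ of degree at most 2. Every nonempty outerplanar graph has such a node.

- If $q$ has degree 0, reject if $D_q$ is empty.
- If $q$ has degree 1, remove from its neighbor's domain the values that have no compatible value in $D_q$.
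- If $q$ has two neighbors $q',q''$, multiply the matrices of $q'q$ and $qq''$ to obtain a matrix for an edge $q'q''$. If that edge already exists, take the entrywise conjunction with its matrix.

In each case delete $q$. The new graph is a minor of the old one, so it is outerplanar, and the answer is unchanged. Accept when no nodes remain. ∎

We also use the standard perfect hash families of color coding [1]. In time $2^{O(k)}n\log n$ one can construct $2^{O(k)}\log n$ maps from an $n$-element set to $\{1,\dots,k\}$ such that every $k$-element subset is mapped injectively by one of them. Take $k=v(H)$ and compose these maps with all bijections $\{1,\dots,k\}\to V(H)$. This gives a family $\mathcal X$ of colorings $V(G)\to V(H)$ such that every injection $g:V(H)\to V(G)$ satisfies $\chi\circ g=\mathrm{id}$ for some $\chi\in\mathcal X$.

**Proof of Theorem 1.** We may assume that $\varepsilon$ is rational and at most 1. For each $m\ge2$, apply Corollary 7 with $\gamma_m=\varepsilon/(8m)$ to obtain $\ell_m$ and $C_m$, and put $W_m=W_{m,\ell_m}$.

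Let $\mathcal H$ consist of all forests and all graphs isomorphic to an induced subgraph of some $W_m$. This class is closed under induced subgraphs. By Lemma 4, its members are bipartite and 2-degenerate, and its treewidth is unbounded.

The girth of $W_m$ exceeds $m$. So a graph $H$ with a cycle can be an induced subgraph of $W_m$ only if $m<v(H)$. Hence $\mathcal H$ is decidable, and for each $H\in\mathcal H$ with a cycle we can compute such an $m$ and an induced copy of $H$ in $W_m$.

On input $(H,G)$, where $H$ has a cycle, proceed as follows.

1. Repeatedly delete a vertex of minimum degree from $G$, orienting its remaining edges away from it. Let $d$ be the largest resulting out-degree, or 1 if $G$ has no edges.
2. If $d>C_mn^{\gamma_m}$, accept.
3. Otherwise, for each orientation of $H$ and each $\chi\in\mathcal X$, use Lemmas 8 and 9 to test for an admissible map on $V(H)$. Accept if some test succeeds, and reject otherwise.

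If step 2 accepts, then $G$ has a subgraph of minimum degree greater than $C_mn^{\gamma_m}$. By Corollary 7 this subgraph contains $W_m$, and hence $H$.

In step 3, every admissible map on $V(H)$ is an embedding. Conversely, an embedding pulls the orientation of $G$ back to an orientation of $H$, and it is admissible for this orientation and some $\chi\in\mathcal X$. So the algorithm is correct.

In step 3 we have $N\le C_m^m\,n^{1+\varepsilon/8}$. Use a matrix multiplication algorithm running in time $O(N^{\omega+\varepsilon/4})$. Since $2\le\omega\le3$,
$$(1+\varepsilon/8)(\omega+\varepsilon/4)\le\omega+3\varepsilon/4 .$$
All other factors are polylogarithmic in $n$ or computably bounded in $v(H)$. The total time is therefore at most $f(v(H))\,n^{\omega+\varepsilon}$.

If $H$ is a forest, skip step 2 and apply Lemma 9 with $Q=H$, $Z_v=\{v\}$ and $m=1$. Then $N=n$, and the same bound holds. ∎

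## 6. Constant-depth circuits

The sequential part of the algorithm is the orientation of the host. We replace it by a constant number of parallel rounds. Circuit size is measured in wires.

**Proof of Theorem 2.** Again let $\varepsilon\le1$ be rational. Put $m=\max(2,t+1)$ and $\gamma=\varepsilon/(20m)$, and take $H=W_{m,\ell}$ and $C$ from Corollary 7. It suffices to treat large $n$. Let $V(G)=\{1,\dots,n\}$, and put
$$P=\lceil n^{5\gamma}\rceil,\qquad N=nP^{m-1}=O(n^{1+\varepsilon/4}).$$

*Orienting the host.* Say that $p$ *separates* a set of vertices if its elements are distinct modulo $p$. Every set of at most $n^{2\gamma}$ vertices is separated by some $p\le P$. Indeed, the product of its pairwise differences has at most $n^{4\gamma}\log_2n$ prime divisors, whereas there are $\Omega(P/\log P)$ primes up to $P$.

Perform $\lceil2/\gamma\rceil$ rounds. In each round, simultaneously delete every remaining vertex whose set of remaining neighbors is separated by some $p\le P$. One round takes constant depth and $O(n^3P)$ wires.

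A vertex that survives a round had degree more than $n^{2\gamma}$ at the start of that round. If $G$ is $H$-free, the remaining graph always has average degree at most $Cn^\gamma$. So at most a $Cn^{-\gamma}$ fraction of its vertices survive each round, and no vertex survives all rounds. The circuit therefore accepts if any vertex survives.

Otherwise, orient each edge away from the end that was deleted first, breaking ties by vertex number. Let $p_x$ be the least separating modulus at the time $x$ was deleted, and label each arc $x\to y$ by $y\bmod p_x$. The arcs leaving any one vertex have distinct labels in $\{0,\dots,P-1\}$. The bits "$x\to y$ is an arc with label $c$" are computed in constant depth with $O(n^3P)$ wires.

*Testing for an admissible map.* Fix an orientation of $H$ and a coloring $\chi\in\mathcal X$. Take the sets $Z_q$ from Lemma 8, with a spanning out-tree for each. An admissible map on $Z_q$ is determined by its *code*, which consists of the image of the root and the labels of the images of the tree arcs. There are at most $N$ codes, and each describes at most one map.

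Following the tree, compute all bits "code $z$ sends $v$ to $x$". From these compute all bits "the image of $v$ under $z$ has an arc to $y$". This takes constant depth and $O(Nn^2)$ wires.

Whether a code describes an admissible map, and whether two codes are compatible, can now each be tested with $O(n)$ wires. So all matrices in Lemma 9 are computed with $O(N^2n)$ wires. Each of the constantly many elimination steps takes constant depth and $O(N^3)$ wires.

Finally, take the disjunction over the $O(\log n)$ pairs of an orientation and a coloring, all of which are hard-wired. The depth is constant, and the size is $O(N^3\log n)=O(n^{3+\varepsilon})$. ∎

## 7. Classes closed under subgraphs

We use two known results.

**Colored embedding** (Grohe [9]; see [6, Lemma 3.1]). For every recursively enumerable class of graphs of unbounded treewidth, the following problem is W[1]-hard with parameter $v(\Gamma)$. Given $\Gamma$ in the class, a graph $G$ and a map $\chi:V(G)\to V(\Gamma)$, decide whether there is an embedding $g:\Gamma\to G$ with $\chi\circ g=\mathrm{id}$.

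**Divisible subdivisions** (Thomassen [15], with the excluded grid theorem). For every planar cubic graph $\Gamma$ and every $q\ge1$, every graph of sufficiently large treewidth contains a subdivision of $\Gamma$ in which each edge becomes a path of length divisible by $q$. This is usually stated for walls. The form here follows because a large enough wall contains a subdivision of $\Gamma$.

**Proof of Theorem 3.** We reduce from colored embedding for connected planar cubic graphs, a class of unbounded treewidth. Let $(\Gamma,G,\chi)$ be an instance. After deleting useless edges of $G$, we may assume that $\chi$ is a homomorphism.

By Thomassen's theorem and closure under subgraphs, $\mathcal H$ contains a subdivision $H$ of $\Gamma$ in which each edge $e$ becomes a path $P_e$ whose length $L(e)$ is a positive multiple of 20. We find $H$ by enumerating $\mathcal H$. Fix a proper coloring $c:V(\Gamma)\to\{1,2,3,4\}$.

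Construct a graph $G^*$ as follows.

- Each $x\in V(G)$ becomes a *center*. For each of the three edges $e$ at $\chi(x)$, attach to $x$ a new path of length $c(\chi(x))$. We call it the *leg* for $e$, and its other end the *port* $(x,e)$.
- For each edge $xy$ of $G$, let $e=\chi(x)\chi(y)$. Join $(x,e)$ to $(y,e)$ by a new path of length $L(e)-c(\chi(x))-c(\chi(y))$. We call it a *wire* over $e$.

Legs have length at most 4, and wires over $e$ have length at least $L(e)-7\ge13$. Centers have degree exactly 3, and only centers and ports can have degree at least 3. Call a path *direct* if it consists of a leg, a wire and a leg. The ends of a direct path are centers that are adjacent in $G$.

The reduction outputs $(H,G^*)$. A colored embedding of $\Gamma$ gives an embedding of $H$ along direct paths. Conversely, let $g:H\to G^*$ be any embedding. It maps $V(\Gamma)$ to centers and ports, so each path $g(P_e)$ consists of whole legs and whole wires.

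*Claim 1. If $e$ minimizes $L(e)$, then $g$ maps both ends of $e$ to centers.*

A path without wires has length at most 8. A path with two wires has length at least $2L(e)-14>L(e)$. So $g(P_e)$ has exactly one wire, say over $e'=u'v'$, and at most two legs at each end of it. Thus
$$L(e)=L(e')+\alpha\,c(u')+\beta\,c(v')\qquad\text{for some }\alpha,\beta\in\{-1,0,1\}.$$
Divisibility by 20 and $c(u')\ne c(v')$ force $\alpha=\beta=0$. So the path is direct.

*Claim 2. Suppose $g(P_e)$ starts at a center and leaves along the leg for $e'$. Then $L(e)\ge L(e')$, and if equality holds then $g(P_e)$ is direct.*

The path must traverse this leg and then a whole wire over $e'$. Hence $L(e)\ge L(e')-4$, and divisibility gives $L(e)\ge L(e')$. In the case of equality, the length that remains after this wire is exactly that of the leg at the port reached. This is too short for another wire, so the path follows that leg.

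We now use these claims to show that every path $g(P_e)$ is direct. Let $T$ be the ball of radius $v(\Gamma)$ around a root in the infinite 3-regular tree. List its edges $f_1,\dots,f_k$ in breadth-first order, and let $T_i$ be the subtree formed by the root and the first $i$ edges. A homomorphism is *locally injective* if it is injective on the neighbors of each vertex. Since $\Gamma$ is cubic, every locally injective homomorphism $T_i\to\Gamma$ extends to one on $T$.

Among all locally injective homomorphisms $\tau:T\to\Gamma$, choose one for which
$$\bigl(L(\tau(f_1)),\dots,L(\tau(f_k))\bigr)$$
is lexicographically least. We prove the following by induction on $i$:

- $g\circ\tau$ maps $V(T_i)$ to centers;
- $g(P_{\tau(f_j)})$ is direct for all $j\le i$;
- $\tau'=\chi\circ g\circ\tau$ is a locally injective homomorphism on $T_i$, and $L(\tau'(f_j))=L(\tau(f_j))$ for all $j\le i$.

The edge $\tau(f_1)$ minimizes $L$, so Claim 1 gives the case $i=0$.

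For the inductive step, let $s$ be the end of $f_{i+1}$ in $T_i$, and put $e=\tau(f_{i+1})$. The path $g(P_e)$ leaves the center $g(\tau(s))$ along the leg for some edge $e'$ at $\tau'(s)$. For each earlier edge $f_j$ at $s$, the path $g(P_{\tau(f_j)})$ uses the leg for $\tau'(f_j)$. This is a different leg, because $\tau$ is locally injective and $g$ is injective. So sending $f_{i+1}$ to $e'$ extends $\tau'$ locally injectively to $T_{i+1}$, and this extends further to $T$. The choice of $\tau$ gives $L(e')\ge L(e)$. By Claim 2, equality holds and $g(P_e)$ is direct. This completes the induction.

Since $\Gamma$ is connected and cubic, $\tau$ maps onto all its edges. So every path $g(P_e)$ is direct, and $g$ restricted to $V(\Gamma)$ embeds $\Gamma$ in $G$.

Put $\sigma=\chi\circ g$ on $V(\Gamma)$. The three paths at a vertex use three different legs, so $\sigma$ is a locally injective endomorphism of $\Gamma$. As $\Gamma$ is cubic, the image of $\sigma$ is closed under taking neighbors. Hence $\sigma$ is surjective, and so it is an automorphism. Then $g\circ\sigma^{-1}$ is a colored embedding of $\Gamma$ in $G$. ∎

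## 8. Open problems

Treewidth does not classify the embedding problem, even for hereditary classes of 2-degenerate bipartite graphs, and we do not know what the correct criterion is. Our patterns have unbounded degree and arbitrarily large clique minors. We leave open whether the conjecture holds for all classes of bounded degree, or for all classes of planar graphs.
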